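# Steklov isospectral deformations of plane domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every smooth bounded plane domain can be approximated in $C^\infty$ by real-analytic domains that admit nontrivial deformations preserving the whole Steklov spectrum. The deformations form infinite-dimensional analytic families of pairwise noncongruent domains. In particular, Steklov spectral rigidity and spectral finiteness both fail, even for strictly convex analytic domains arbitrarily close to a disk.

## 1. Introduction

A *domain* is a bounded connected open set $\Omega\subset\mathbb C$ with $C^\infty$ boundary. Its Steklov eigenvalues $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ are those of the problem
$$\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma u\ \text{ on }\partial\Omega .$$
How many noncongruent domains can share this spectrum? Malkovich and Sharafutdinov ask this in [MS, §1]. The best known results are as follows.

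* **Uniqueness.** Disks [E, GPPS] and circular annuli [JW1] are determined by their spectra.
* **Finiteness.** Almost every convex polygon is isospectral to at most finitely many convex polygons [DGMRV].
* **Compactness.** Isospectral sets are precompact in $C^\infty$. Jollivet and Sharafutdinov [JS] proved this for simply connected domains, and Jin and Wang [JW2] proved it in general.
* **Non-uniqueness.** Hu, Shi and Tang [HST] answered [GP, Open Problem 6] using Sunada's method. They constructed *pairs* of noncongruent isospectral domains, which are analytic, strictly convex and close to a disk.

These results leave open whether an isospectral set can be infinite, and whether it can contain a nontrivial curve. The second question is the Steklov form of the spectral rigidity problem for plane domains (see [Z] for the Laplacian). We answer both.

**Theorem.** *Let $\Omega_0$ be any domain. Every $C^\infty$ neighbourhood of $\Omega_0$ contains a family of domains $\Omega_p$, indexed by the open unit ball of an infinite-dimensional real Banach space, with the following properties.*

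1. *Each $\Omega_p$ has real-analytic boundary. Moreover $\Omega_p=f_p(\Omega)$ for a fixed domain $\Omega$ and conformal maps $f_p$, and $p\mapsto f_p\in C^k(\overline\Omega)$ is real-analytic for every $k$.*
2. *All the $\Omega_p$ have the same Steklov spectrum, with multiplicities.*
3. *No two of them are congruent.*

If $\Omega_0$ is a disk and the neighbourhood is small, all the $\Omega_p$ are strictly convex. Compared with [HST], pairs are replaced by infinite-dimensional families, and these occur near every domain of every connectivity. To my knowledge, no infinite Steklov isospectral family of plane domains was known. The approximation is necessary, since the disk itself is rigid.

**The idea.** Pereira [P] studies a thin domain whose boundary carries two oscillations, at different scales and with slowly varying profiles. They enter the limit operator $-p^{-1}(qu')'$ differently: the teeth of the faster oscillation contribute to $p$ but not to $q$. Two oscillations thus give separate control of two effective coefficients.

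We also use boundary oscillations, with a similar separation at all scales at once. High Steklov eigenvalues come in pairs, and the $n$-th pair lives in a boundary layer of thickness about $1/n$. Its two effective coefficients are its splitting and its mean. The oscillation of frequency $2n$ governs the splitting. The oscillation of frequency near $n$ governs the mean, through its slowly varying profile. We compute both with errors uniform in $n$, and show that they can all be held fixed while infinitely many parameters remain free.

No theorem of [P] is needed. The reduction to $2\times2$ matrices, and the comparison of splittings with Fourier coefficients, are borrowed from the theory of Hill's operator [KM]. Oscillating boundaries were used in [BN] to match Steklov spectra approximately.

## 2. The Dirichlet-to-Neumann matrix

Let $\Omega$ have real-analytic boundary curves $\Gamma_1,\dots,\Gamma_b$, where $\Gamma_1$ is the outer curve and $\Gamma_\alpha$ has length $2\pi/a_\alpha$. Let $\gamma$ parametrize $\partial\Omega$ by $b$ copies of $\mathbb T=\mathbb R/2\pi\mathbb Z$, at constant speed on each copy and with $\Omega$ on the left. Boundary functions become $\mathbb C^b$-valued functions on $\mathbb T$. Products and compositions are taken componentwise.

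We use the measure $ds/2\pi$ and write
$$e_n=e^{ins},\qquad D=-i\partial_s,\qquad \langle n\rangle=1+|n|,\qquad a=\operatorname{diag}(a_\alpha).$$
An operator $M$ has matrix entries $M_{mn}=\langle Me_n,e_m\rangle$, which are $b\times b$ blocks. When we work on one circle, the same symbol denotes the corresponding diagonal entry of the block.

Define $\Lambda$ by
$$\langle\Lambda f,f\rangle=\frac1{2\pi}\min\Big\{\int_\Omega|\nabla u|^2:\ u\circ\gamma=f\Big\}.$$
The Steklov spectrum is the spectrum of $a^{1/2}\Lambda a^{1/2}$. Put
$$K=\Lambda-|D|,\qquad Q=\Lambda-D .$$
The next fact is known (compare [PST]); we include a short proof.

**Lemma 1.** *There are $C,c>0$ such that $|K_{mn}|\le Ce^{-c(|m|+|n|)}$.*

*Proof.* By Stokes' theorem,
$$\langle Qf,f\rangle=\frac2\pi\min\Big\{\int_\Omega|\bar\partial u|^2:u\circ\gamma=f\Big\}\ge0.$$
Let $f=e_n$ on one circle, with $n\geq1$, and $f=0$ on the others. Continue $\gamma$ conformally to a thin strip and take $u(\gamma(s+iy))=\chi(y)e^{in(s+iy)}$, where $\chi$ is a cutoff equal to $1$ near $0$. This gives $\langle Qf,f\rangle\le Ce^{-2cn}$.

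Now $Kf=Qf$, and $|Q_{mm}|\le C\langle m\rangle$ by the trace theorem. The Cauchy–Schwarz inequality for $Q$ gives $|K_{mn}|\le C\langle m\rangle^{1/2}e^{-cn}$. Since $K$ is real and symmetric, it suffices to treat $n\ge|m|$, and the lemma follows. ∎

Fix $r\in(0,1)$ such that

**(A)** $\quad|K_{mn}|\le Cr^{2(|m|+|n|)}$.

Set $\omega_j=r^{|j|}\langle j\rangle^{-3}$ and $\varpi_j=\langle j\rangle\omega_j$. Let $X$ be the complex Banach space of functions $\xi:\mathbb T\to\mathbb C^b$ with
$$\|\xi\|=\sup_j|\hat\xi(j)|/\omega_j<\infty,$$
and let $X_{\mathbb R}$ consist of its real-valued elements. On each circle we use the coordinates
$$x_j=\hat\xi(-j)/\omega_j,\qquad x_j^*=\hat\xi(j)/\omega_j\qquad(j\ge1),$$
and we put $x_j=x_j^*=0$ for $j\le0$. For real $\xi$ we have $x_j^*=\bar x_j$.

For small $\xi\in X_{\mathbb R}$, the map $\phi(s)=s+\xi(s)$ is an analytic diffeomorphism of each circle. Define a weight $\rho_\xi$ on $\partial\Omega$ by
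$$\rho_\xi\circ\gamma=(\phi^{-1})'.$$
Let $\sigma_k(\xi)$ be the eigenvalues of $\Delta u=0$, $\partial_\nu u=\sigma\rho_\xi u$. Using the parametrization $\gamma\circ\phi$ in the Rayleigh quotient shows that they are the eigenvalues of
$$A^\xi=a^{1/2}\Lambda^\xi a^{1/2},\qquad \text{where }\Lambda^\xi=U^*\Lambda U,\quad Uf=f\circ\phi^{-1}.$$
Write $K^\xi=\Lambda^\xi-|D|$. On each circle put
$$q_{kl}=r^{-k-l}Q_{kl}.$$
Since $Q_{kl}=(|l|-l)\delta_{kl}+K_{kl}$, the Hermitian matrix $(q_{kl})$ is absolutely summable by (A).

Below, $O(\cdot)$ is uniform in $n$ and $\xi$, and $o(1)$ tends to zero as $n\to+\infty$ uniformly in $\xi$.

**Lemma 2.** *Assume (A). The entries of $K^\xi$ extend holomorphically to a ball $B=\{\|\xi\|<\delta\}\subset X$, on which*
$$|K^\xi_{mn}|\le C\langle m\rangle\langle n\rangle\,\omega_{|m|+|n|}.\tag{1}$$
*On each circle, for $n\ge1$,*
$$\frac{K^\xi_{-n,n}}{2n^2\omega_{2n}}=-ix_{2n}+O(\|\xi\|^2)+o(1),\qquad \frac{K^\xi_{n,-n}}{2n^2\omega_{2n}}=ix^*_{2n}+O(\|\xi\|^2)+o(1),\tag{2}$$
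$$\frac{K^\xi_{nn}}{n^2\omega_n^2}=\frac{K^\xi_{-n,-n}}{n^2\omega_n^2}=\sum_{k,l}q_{kl}\,x^*_{n-k}x_{n-l}+O(\|\xi\|^3)+o(1).\tag{3}$$
*Also, $\xi\mapsto\phi^{-1}-\mathrm{id}$ is real-analytic from $B\cap X_{\mathbb R}$ into every $C^k$.*

*Proof.* The norms
$$\sup_j\frac{|\hat f(j)|}{\varpi_j}\ \text{ on }\mathbb T,\qquad \sup_{p,q}\frac{|\hat f(p,q)|}{\omega_{|p|+|q|}}\ \text{ on }\mathbb T^2$$
are submultiplicative up to a constant. Indeed, in each term of a convolution one of the two frequencies has at least half the size of their sum, and the polynomial weights are summable. So both norms define Banach algebras.

*Step 1: the matrix of $U$.* A change of variables gives
$$U_{ln}=\big[(1+\xi')e^{-il\xi}\big]^{\wedge}(l-n).\tag{4}$$
This is holomorphic in $\xi$, with first-order Taylor polynomial $\delta_{ln}-in\hat\xi(l-n)$. For real $\xi$ we have $\overline{U_{ln}}=U_{-l,-n}$.

In the first algebra, the bracket in (4) has norm at most $Ce^{C|l|\delta}$, which is at most $Cr^{-|l|/2}$ for small $\delta$. Moreover $\varpi_{l-n}\le\varpi_n\langle l\rangle^2r^{-|l|}$ always, and $\varpi_{l-n}\le\varpi_nr^{|l|}$ if $ln\le0$. Hence
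$$|U_{ln}|\le C\varpi_n\langle l\rangle^2r^{-3|l|/2},\qquad\text{and}\qquad |U_{ln}|\le C\varpi_nr^{|l|/2}\ \text{ if }ln\le0.\tag{5}$$
By (A), the sum $(U^*KU)_{mn}=\sum_{k,l}U_{-k,-m}K_{kl}U_{ln}$ is holomorphic on $B$, and
$$|(U^*KU)_{mn}|\le C\varpi_m\varpi_n.\tag{6}$$

Similarly, the $l$-th Fourier coefficient of $\phi^{-1}-\mathrm{id}$ is $-[\xi(1+\xi')e^{-il\xi}]^\wedge(l)$. It is holomorphic and $O(r^{|l|/2})$. This proves the last assertion of the lemma.

*Step 2: proof of (1) and (2).* On one circle,
$$\langle|D|f,g\rangle=-2\iint\log|e^{is}-e^{it}|\,f'(t)\overline{g'(s)}\,\frac{ds\,dt}{4\pi^2}.$$
Changing variables, we obtain
$$(U^*|D|U-|D|)_{mn}=-2mn\,\hat L(m,-n),\qquad L(s,t)=\log\frac{\sin\frac{\phi(s)-\phi(t)}2}{\sin\frac{s-t}2}.\tag{7}$$
Put $d=\frac12(\xi(s)-\xi(t))$ and $Z=d\cot\frac{s-t}2$. Then $L=\log\big(\cos d+Z\,\frac{\sin d}d\big)$.

Summing a finite geometric series for $\xi=e_j$ shows that
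$$\hat Z(p,q)=\tfrac i2(\operatorname{sgn}p+\operatorname{sgn}q)\,\hat\xi(p+q).$$
This vanishes unless $|p+q|=|p|+|q|$. Therefore $\xi\mapsto d$ and $\xi\mapsto Z$ are bounded linear maps into the second algebra. For small $\delta$, it follows that $L$ is a bounded holomorphic map from $B$ into that algebra, with $L=Z+O(\|\xi\|^2)$.

Now (6) and (7) give (1). They also give (2), because $\varpi_n^2/(n^2\omega_{2n})=O(n^{-3})$.

*Step 3: proof of (3).* For real $\xi$ we have $U^*DU=D$, so $\Lambda^\xi-D=U^*QU$. Also $K^\xi$ is real and symmetric. Thus, for $n\geq1$,
$$K^\xi_{-n,-n}=K^\xi_{nn}=\sum_{k,l}U_{-k,-n}Q_{kl}U_{ln}.\tag{8}$$
Put $w_l=r^{|l|/2}$ for $l\le0$ and $w_l=\langle l\rangle^2r^{-3l/2}$ for $l>0$. Then $r^{-l}\le w_l$ and $\sum|Q_{kl}|w_kw_l<\infty$. By (5), both $U_{ln}/(n\omega_n)$ and $U_{-l,-n}/(n\omega_n)$ are $O(w_l)$ on $B$. In particular, (8) extends to complex $\xi$.

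For $n>l$, Cauchy's estimates give
$$\frac{U_{ln}}{n\omega_n}=-i\frac{\omega_{n-l}}{\omega_n}x_{n-l}+O(w_l\|\xi\|^2),\qquad \frac{U_{-l,-n}}{n\omega_n}=i\frac{\omega_{n-l}}{\omega_n}x^*_{n-l}+O(w_l\|\xi\|^2),$$
and the linear terms are $O(w_l\|\xi\|)$. For fixed $l$ we have $\omega_{n-l}/\omega_n\to r^{-l}$. Dominated convergence in (8), with majorant $C|Q_{kl}|w_kw_l$, proves (3). ∎

## 3. The two effective coefficients

We now assume also

**(B)** $\quad|a_\alpha n-a_{\alpha'}m|\ge cn^{-2}$ for some $c>0$ and all $\alpha\ne\alpha'$, $n\ge1$, $m\in\mathbb Z$.

This holds for almost every $(a_1,\dots,a_b)$, and it is vacuous if $b=1$.

For $n\geq1$, the number $a_\alpha n$ is then a double eigenvalue of $a|D|$. Let $\sigma^-_{\alpha,n}\le\sigma^+_{\alpha,n}$ be the eigenvalues of $A^\xi$ that occupy the same two positions in increasing order. They are determined by the normalized squared splitting and the normalized mean,
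$$\mathsf g_{\alpha,n}=\Big(\frac{\sigma^+_{\alpha,n}-\sigma^-_{\alpha,n}}{4a_\alpha n^2\omega_{2n}}\Big)^2,\qquad \mathsf m_{\alpha,n}=\frac{\sigma^+_{\alpha,n}+\sigma^-_{\alpha,n}-2a_\alpha n}{2a_\alpha n^2\omega_n^2}.$$

**Proposition 3.** *Assume (A) and (B). There is $n_0$ such that, for $n\ge n_0$, these functions extend holomorphically to $B$. In the coordinates of the $\alpha$-th circle,*
$$\mathsf g_{\alpha,n}=x^*_{2n}x_{2n}+O(\|\xi\|^3)+o(1),$$
$$\mathsf m_{\alpha,n}=\sum_{k,l}q_{kl}x^*_{n-k}x_{n-l}+O(\|\xi\|^3)+o(1).$$
*For real $\xi\in B$ and $n\geq n_0$, the pair $\sigma^\pm_{\alpha,n}$ is separated from all the other eigenvalues.*

*Proof.* Write $A^\xi=a|D|+V$ and $\lambda=a_\alpha n$. Let $P$ be the orthogonal projection onto the span $E$ of $e_{\pm n}$ on the $\alpha$-th circle, and let $P'=1-P$. Let $\Pi$ be the spectral projection of $a|D|$ for $[0,\lambda/2]$.

By (1), $V$ is a bounded holomorphic family of bounded operators on $B$, and
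$$\|V-\Pi V\Pi\|\le Ce^{-cn},\qquad \|VP\|+\|PV\|\le C\varpi_n,\qquad\|(1-\Pi)VP\|\le C\varpi_ne^{-cn}.\tag{9}$$

Let $A'=a|D|+\Pi V\Pi$. For large $n$, the operator $A'-\lambda$ is invertible on $E^\perp$. Its inverse has norm $O(1/n)$ on the range of $\Pi$. By (B), it has norm $O(n^2)$ on the rest of $E^\perp$. Hence $T=(P'(A^\xi-\lambda)P')^{-1}$ exists on $E^\perp$ and differs from that inverse by $O(n^4e^{-cn})$. With (9), this gives
$$\|T\|\le Cn^2,\qquad\|TP'VP\|\le C\varpi_n/n .$$

The graph of a linear map $W:E\to E^\perp$ is invariant under $A^\xi$ if
$$W=-TP'VP+TW(PVP+PVW).$$
For large $n$, the right side is a contraction of the unit ball, with constant $O(n^2\varpi_n)$. Its fixed point is holomorphic in $\xi$ and satisfies $\|W\|\le C\varpi_n/n$. On this graph, $A^\xi$ is represented by the $2\times2$ matrix
$$H=\lambda+PVP+PVW=\lambda+a_\alpha\begin{pmatrix}K^\xi_{nn}&K^\xi_{n,-n}\\K^\xi_{-n,n}&K^\xi_{-n,-n}\end{pmatrix}+O(\varpi_n^2/n).\tag{10}$$

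Now let $\xi$ be real. Then $A'$ is self-adjoint, and $\lambda$ is a double eigenvalue of $A'$ in the same positions as for $a|D|$. It lies at distance at least $cn^{-2}$ from the rest of the spectrum of $A'$. By (9) and the min–max principle, $\sigma^\pm_{\alpha,n}=\lambda+O(e^{-cn})$, and these are the only eigenvalues of $A^\xi$ within $cn^{-2}/2$ of $\lambda$. They are therefore the eigenvalues of $H$, so
$$\sigma^++\sigma^-=\operatorname{tr}H,\qquad(\sigma^+-\sigma^-)^2=(H_{11}-H_{22})^2+4H_{12}H_{21}.$$
These formulas give the holomorphic extensions. The error in (10) is both $o(n^2\omega_n^2)$ and $o(n^2\omega_{2n})$, so (2) and (3) give the expansions. ∎

## 4. From weights to plane domains

Consider the following condition.

**(C)** The real-linear map $R\mapsto\big(\int_{\Gamma_\alpha}\operatorname{Re}R'\,|dz|\big)_{\alpha}$, defined on rational functions with poles off $\overline\Omega$, is onto $\mathbb R^b$.

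If $b=1$, this holds by taking $R=z$.

**Lemma 4.** *Assume (A) and (C). There is a real-analytic map $\mathcal C$ from a neighbourhood of $0$ in $X_{\mathbb R}$ to $\mathbb R^{3b-3}$, with $\mathcal C(0)=0$, such that:*

1. *$d\mathcal C(0)$ extends to a continuous surjection on $C^\infty(\mathbb T;\mathbb R^b)$. In particular, $\mathcal M=\mathcal C^{-1}(0)$ is an analytic submanifold near $0$.*
2. *For small $\xi\in\mathcal M$ there is a conformal map $f_\xi$ of $\Omega$ onto a domain $\Omega_\xi$ with analytic boundary, with $|f_\xi'|=\rho_\xi$ on $\partial\Omega$. It depends analytically on $\xi$ in every $C^k(\overline\Omega)$, and $f_0=\mathrm{id}$.*

*Proof.* Fix $z_0\in\Omega$, and a point $p_\alpha$ inside the hole bounded by $\Gamma_\alpha$ for each $\alpha\ge2$. The harmonic extension of a smooth real boundary function $v$ is uniquely of the form
$$\operatorname{Re}g+\sum_{\alpha\ge2}c_\alpha\log|z-p_\alpha|,\qquad g\text{ holomorphic},\quad\operatorname{Im}g(z_0)=0 .$$
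By the Schauder estimates, $c_\alpha$ and $g\in C^k(\overline\Omega)$ are bounded linear functions of $v\in C^{k+1}$. Take $v=\log\rho_\xi$, which is analytic in $\xi$ by Lemma 2, and set
$$\mathcal C(\xi)=\Big(c_\alpha,\ \oint_{\Gamma_\alpha}e^g\,dz\Big)_{\alpha\ge2}.$$

If $\mathcal C(\xi)=0$, then $f_\xi=z_0+\int_{z_0}^ze^g$ is single-valued and $|f_\xi'|=\rho_\xi$ on $\partial\Omega$. It extends holomorphically across the boundary, because $v$ is analytic. It is injective on $\overline\Omega$, because it is $C^1$-close to the identity. This proves the second assertion.

For the first, $d\mathcal C(0)\eta=(c_\alpha,\oint_{\Gamma_\alpha}g\,dz)_{\alpha\ge2}$, where now $v\circ\gamma=-\eta'$. Every smooth $v$ with mean zero on each curve arises in this way. Take
$$v=\sum_{\alpha\ge2}\Big(c_\alpha\log|z-p_\alpha|+\operatorname{Re}\frac{d_\alpha}{z-p_\alpha}\Big)+\operatorname{Re}R'.$$
The numbers $c_\alpha\in\mathbb R$ and $d_\alpha\in\mathbb C$ produce any prescribed value. By (C), we can choose $R$ to make all the means zero, and this does not change the value. ∎

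For $b=1$ this is the classical construction by outer functions, also used in [HST].

The map $f_\xi\circ\gamma\circ\phi$ is a constant-speed parametrization of $\partial\Omega_\xi$, with the same numbers $a_\alpha$. By conformal invariance of the Dirichlet integral, the associated operator is $\Lambda^\xi$. Hence **the Steklov eigenvalues of $\Omega_\xi$ are the $\sigma_k(\xi)$.**

## 5. Independence of the two coefficients

The *symbol* of a sequence $c\in\ell^1(\mathbb Z)$ is $c(\tau)=\sum c_le^{-il\tau}$. On each circle put $\beta_l=\sum_kq_{kl}$. We need two more conditions.

**(D)** The curve $\Gamma_1$ has no nontrivial Euclidean symmetry.

**(E)** On each circle, $\beta(\tau)\ne0$ for all real $\tau$, and $\beta(\tau)\ne\overline{\beta(-\tau)}$ for all real $\tau\notin2\pi\mathbb Z$.

**Lemma 5.** *Every $C^\infty$ neighbourhood of $\Omega_0$ contains a domain with analytic boundary that satisfies (A)–(E) for some $r$.*

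*Proof. Step 1: conditions (B), (C), (D).* Curves without symmetry form an open dense set, so we may start with an analytic domain satisfying (D). Dilating the individual boundary curves by suitable factors near $1$ gives (B). If $b\ge2$, we claim that (C) holds after an arbitrarily small translation of $\Gamma_2$.

Suppose (C) fails. Using both $R$ and $iR$, we find real numbers $c_\alpha$, not all zero, with $\sum c_\alpha\int_{\Gamma_\alpha}R'|dz|=0$ for all $R$. Let $\theta$ be the tangent angle and $\kappa$ the curvature. Integration by parts gives
$$\sum_\alpha\oint_{\Gamma_\alpha}R\,c_\alpha\kappa e^{-2i\theta}\,dz=0.$$
So the Cauchy integral of $c_\alpha\kappa e^{-2i\theta}$ vanishes off $\overline\Omega$. By Plemelj's formula, $c_\alpha\kappa e^{-2i\theta}$ is the boundary value of a holomorphic function $\Phi\not\equiv0$, which extends across the analytic boundary. It follows that no $c_\alpha$ is zero. Normalize $c_1=1$, so that $\Gamma_1$ alone determines $\Phi$.

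Suppose (C) fails for all small translates $\Gamma_2+w$. Then the same $\Phi$ occurs for all of them. For fixed $z\in\Gamma_2$, the values $\Phi(z+w)$ then lie on a fixed line, so $\Phi$ is constant. But $\kappa e^{-2i\theta}$ cannot be a nonzero constant on a closed curve. This proves the claim.

*Step 2: $\beta$ has no zeros.* On one circle put
$$\mathcal K(s,t)=-\frac1{2\sin^2\frac{s-t}2}+\sum_{k,l}K_{kl}e^{iks-ilt}.$$
For real $s\ne t$ this is the Schwartz kernel of $\Lambda$. It is a positive multiple of the outward normal derivative of the Poisson kernel, so it is negative by Hopf's lemma. The function $\sin^2\frac{s-t}2\,\mathcal K(s,t)$ is thus negative on the whole real torus. It is holomorphic near the torus by Lemma 1, so it has no zeros in a complex neighbourhood.

Write $r=e^{-h}$. Summing the series that defines $\beta$ gives
$$\beta(\tau)=\mathcal K(-ih,\tau+ih).$$
Fix $h>0$ so small that this never vanishes and that $|K_{mn}|\le Cr^{4(|m|+|n|)}$.

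*Step 3: the rest of (E).* Let $\mathcal P_d$ be the space of $\mathbb R^b$-valued trigonometric polynomials of degree at most $d$. The polynomial
$$p_\tau(s)=\prod_{t\in(0,\tau,-\tau)}\big(\cosh h-\cos(s-t)\big)^2$$
has degree six and is positive on $\mathbb R$. It vanishes at least to second order at $ih$ and $\pm\tau+ih$.

The union of the spaces $p_\tau\mathcal P_d$ is dense in $C^\infty$. By Lemma 4 and compactness in $\tau$, there is therefore a single $d$ such that $d\mathcal C(\eta)$ is onto on $p_\tau\mathcal P_d$ for all $\tau$ and all small $\eta\in\mathcal P_{d+6}$. Let $\mathcal N$ be a small neighbourhood of $0$ in the finite-dimensional manifold $\mathcal M\cap\mathcal P_{d+6}$.

At every point of $\mathcal N$, tangent vectors can have arbitrary complex values and first derivatives at the distinct points among $ih,\pm\tau+ih$ (modulo $2\pi$). To see this, use Hermite interpolation at these points and their conjugates to find an element of $\mathcal P_6$ with the given data. Then add an element of $p_\tau\mathcal P_d$ to make it tangent.

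For $\eta\in\mathcal N$ let $\phi=\mathrm{id}+\eta$. The kernel of $\Lambda^\eta$ is $\phi'(s)\phi'(t)\mathcal K(\phi(s),\phi(t))$. Estimate (1), applied with $r^2$ in place of $r$, shows that $\Omega_\eta$ satisfies (A). By analytic continuation, its symbol is
$$\beta_\eta(\tau)=\phi'(-ih)\,\phi'(\tau+ih)\,\mathcal K\big(\phi(-ih),\phi(\tau+ih)\big),$$
which has no zeros if $\mathcal N$ is small. Put $F(\eta,\tau)=\beta_\eta(\tau)-\overline{\beta_\eta(-\tau)}$.

Let $\tau\notin\pi\mathbb Z$. Vary $\eta'(\tau+ih)$ by $w\in\mathbb C$, keeping the other values and derivatives at the three points fixed. The first variation of $F$ is $w\beta_\eta(\tau)/\phi'(\tau+ih)$. So $F$ is a submersion to $\mathbb C$ on the set $\tau\notin\pi\mathbb Z$. Its zero set there has dimension $\dim\mathcal N-1$, and hence projects to a null subset of $\mathcal N$.

At $\tau=\pi$, the same variation shows that $F(\cdot,\pi)=2i\operatorname{Im}\beta_\eta(\pi)$ is a submersion to $i\mathbb R$. Its zero set is also null.

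Thus (E) holds on every circle for almost every $\eta\in\mathcal N$. Replace $\Omega$ by $\Omega_\eta$ for such a small $\eta$. Condition (B) is unchanged, and (C) and (D) are open conditions. ∎

**Lemma 6.** *Assume (E). On each circle there is a bounded real-linear operator $\mathcal S$ such that*
$$(\mathcal Ty)_n=\big(\operatorname{Re}y_{2n},\ \operatorname{Re}(\beta*y)_n,\ (\mathcal Sy)_n\big)$$
*defines an isomorphism $\mathcal T:\ell^\infty(\mathbb Z;\mathbb C)\to\ell^\infty(\mathbb Z;\mathbb R^3)$. Moreover, for each fixed $J$,*
$$\sup\{|(\mathcal Ty)_n|:\ \|y\|_\infty\le1,\ y_j=0\text{ for }j>J\}\to0\qquad(n\to+\infty).\tag{11}$$

*Proof.* By Wiener's lemma, $\beta$ has a convolution inverse $\vartheta\in\ell^1$. Write $\beta*y=u+iv$, with $u$ and $v$ real sequences. Then $y\mapsto(u,v)$ is an isomorphism, and
$$\operatorname{Re}y=(\operatorname{Re}\vartheta)*u-c*v,\qquad\text{where } c_l=\operatorname{Im}\vartheta_l .\tag{12}$$
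The symbol of $c$ is $\frac1{2i}\big(1/\beta(\tau)-1/\overline{\beta(-\tau)}\big)$. By (E), it vanishes only on $2\pi\mathbb Z$.

Put $c^e_k=c_{2k}$, $c^o_k=c_{2k-1}$, $v^e_k=v_{2k}$ and $v^o_k=v_{2k+1}$. Then
$$(c*v)_{2n}=(c^e*v^e+c^o*v^o)_n,\qquad c(\tau)=c^e(2\tau)+e^{i\tau}c^o(2\tau).$$
Since $c(\tau)$ and $c(\tau+\pi)$ never vanish together, the symbols $c^e$ and $c^o$ have no common zero. With the notation $\check c_k=c_{-k}$, define
$$\mathcal Sy=-\check c^{\,o}*v^e+\check c^{\,e}*v^o.$$
The map $(v^e,v^o)\mapsto((c*v)_{2n},(\mathcal Sy)_n)$ is a matrix convolution. Its symbol has determinant $|c^e|^2+|c^o|^2>0$, so it is invertible by Wiener's lemma. Together with (12), this shows that $\mathcal T$ is an isomorphism. Property (11) holds because all the convolution kernels lie in $\ell^1$. ∎

## 6. Proof of the Theorem

Take $\Omega$ and $r$ from Lemma 5. By Lemma 4, the domain $\Omega_\xi$ lies in the prescribed neighbourhood of $\Omega_0$ for all small $\xi\in\mathcal M$.

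**Step 1: oscillations at every scale.** Choose a finite-dimensional space $Y$ of real trigonometric polynomials on which $d\mathcal C(0)$ is an isomorphism. Let $\zeta=\sum_{j\ne0}\omega_je_j$ on each circle. For small $\varepsilon>0$, the implicit function theorem gives
$$\xi_\varepsilon\in\mathcal M\cap(\varepsilon\zeta+Y),\qquad\|\xi_\varepsilon\|\le C\varepsilon.$$
Its coordinates satisfy $x_j=\varepsilon$ for all $j$ beyond a fixed index.

**Step 2: control of all high eigenvalues.** For large $N$, let $I_N=\{(\alpha,n):a_\alpha n>N\}$ and define
$$\Psi(\xi)=\Big(\frac{\mathsf g_{\alpha,n}(\xi)}{2\varepsilon},\ \frac{\mathsf m_{\alpha,n}(\xi)}{2\varepsilon},\ (\mathcal Sx)_n\Big)_{(\alpha,n)\in I_N}\in\ell^\infty(I_N;\mathbb R^3).$$
Here $\mathcal S$ and $x$ refer to the $\alpha$-th circle. By Proposition 3, the first two components are uniformly bounded holomorphic functions on $B$. The third is bounded and linear. Hence $\Psi$ is real-analytic on $B\cap X_{\mathbb R}$.

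We claim that, for $\varepsilon$ small and then $N$ large, the restriction of $d\Psi(\xi_\varepsilon)$ to $T_{\xi_\varepsilon}\mathcal M$ has a bounded right inverse.

Let $\eta\in X_{\mathbb R}$ have coordinates $y_j$. At $\xi_\varepsilon$, the quadratic terms in Proposition 3 have derivatives
$$2\varepsilon\operatorname{Re}y_{2n}\qquad\text{and}\qquad 2\operatorname{Re}\sum_{k,l}q_{kl}\bar x_{n-k}y_{n-l}=2\varepsilon\operatorname{Re}(\beta*y)_n+o(1)\|\eta\|$$
in the direction $\eta$. The remainders are $O(\varepsilon^3)+o(1)$ on the complex ball of radius $\varepsilon$ about $\xi_\varepsilon$. By Cauchy's estimate, their differentials at $\xi_\varepsilon$ have norm $O(\varepsilon^2)+o(1)/\varepsilon$. Therefore
$$\big|(d\Psi(\xi_\varepsilon)\eta)_{\alpha,n}-(\mathcal Ty)_n\big|\le\big(C\varepsilon+\varepsilon^{-2}o(1)\big)\|\eta\|.\tag{13}$$

Given $w\in\ell^\infty(I_N;\mathbb R^3)$, extend it by zero and apply $\mathcal T^{-1}$ on each circle. Discard the entries with $j\le0$, and form the real mean-zero function with the remaining coordinates. Finally, add the unique element of $Y$ that makes this function tangent to $\mathcal M$ at $\xi_\varepsilon$. Call the result $Gw$.

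The linear operator $G$ is bounded independently of $\varepsilon$ and $N$. The coordinates of $Gw$ differ from $\mathcal T^{-1}w$ only below a fixed index, and there by $O(\|w\|)$. So (11) and (13) give
$$\limsup_{N\to\infty}\|d\Psi(\xi_\varepsilon)G-\mathrm{Id}\|\le C\varepsilon.$$
Fix $\varepsilon$ small, and then $N$ large, so that this norm is below $1/2$. A Neumann series proves the claim.

The claim persists on an open neighbourhood $\mathcal U$ of $\xi_\varepsilon$ in $\mathcal M$. By the analytic implicit function theorem, the level sets of $(\mathsf g_{\alpha,n},\mathsf m_{\alpha,n})_{I_N}$ in $\mathcal U$ are analytic Banach submanifolds, which we call *leaves*. The differential of the third component of $\Psi$ maps each tangent space of a leaf onto $\ell^\infty(I_N)$. So the leaves are infinite-dimensional.

Let $k_0$ be the number of eigenvalues of $a|D|$ in $[0,N]$. On each leaf, every $\sigma_k$ with $k\ge k_0$ is constant.

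**Step 3: the remaining finitely many conditions.** Let $\kappa_\xi(s)$ be the curvature of the outer boundary of $\Omega_\xi$ at the point $f_\xi(\gamma(\phi(s)))$. Its Fourier coefficients are analytic in $\xi$. This follows from Lemmas 2 and 4 after the substitution $s=\phi^{-1}(t)$.

By (D), no nontrivial map $s\mapsto\pm s+c$ preserves $\kappa_0$. The stabilizers in $O(2)$ of the Fourier truncations of $\kappa_0$ form a decreasing sequence of closed subgroups with trivial intersection. Hence the truncation at some order $J$ has trivial stabilizer. This is an open condition. We take $\varepsilon$ and $\mathcal U$ in Step 2 small enough that it holds for $\kappa_\xi$ whenever $\xi\in\mathcal U$.

Let $\Theta$ be the following finite list of real functions on $\mathcal U$:

* the power sums $\sum_{k<k_0}\sigma_k(\xi)^l$, for $1\le l\le k_0$;
* the real and imaginary parts of $\hat\kappa_\xi(j)$, for $|j|\le J$;
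* the values of $\xi$ at three fixed distinct points of each circle.

By Proposition 3, $\sigma_{k_0-1}<\sigma_{k_0}$. So the power sums are locally traces of contour integrals of the resolvent of $A^\xi$. Thus $\Theta$ is analytic.

Choose $\xi_*\in\mathcal U$ at which the rank $\varrho$ of $d\Theta$ along the leaf is maximal. Choose $\varrho$ components of $\Theta$ whose differentials along the leaf are independent at $\xi_*$. Near $\xi_*$, their common level set in that leaf is a connected analytic submanifold $\mathcal L$ of codimension $\varrho$. It is infinite-dimensional.

By maximality of $\varrho$, near $\xi_*$ the differentials along the leaf of the other components are linear combinations of the chosen ones. So all of $\Theta$ is constant on $\mathcal L$. The power sums determine $\sigma_0,\dots,\sigma_{k_0-1}$. Hence **all the domains $\Omega_\xi$, $\xi\in\mathcal L$, have the same Steklov spectrum.**

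**Step 4: noncongruence.** Let $\xi_1,\xi_2\in\mathcal L$, and put $\phi_j=\mathrm{id}+\xi_j$. Suppose a Euclidean isometry $I$ maps $\Omega_{\xi_1}$ onto $\Omega_{\xi_2}$.

It maps outer curve to outer curve. In the constant-speed parameters it therefore induces a map $s\mapsto\pm s+c$, with $\kappa_{\xi_2}(\pm s+c)=\kappa_{\xi_1}(s)$. The two curvatures have the same truncation at order $J$, and this truncation has trivial stabilizer. So the induced map is the identity. In particular, $I$ preserves orientation.

Thus $f_{\xi_2}^{-1}\circ I\circ f_{\xi_1}$ is a conformal automorphism of $\Omega$ that sends $\gamma(\phi_1(s))$ to $\gamma(\phi_2(s))$ on $\Gamma_1$. By the last group of conditions in $\Theta$, it fixes three boundary points. By Koebe's theorem, $\Omega$ is conformally equivalent to a domain bounded by circles, and the automorphisms of such a domain are Möbius maps. So this automorphism is the identity.

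It follows that $|f_{\xi_1}'|=|f_{\xi_2}'|$, and hence $(\phi_1^{-1})'=(\phi_2^{-1})'$. Since $\phi_1$ and $\phi_2$ agree at a point of each circle, $\xi_1=\xi_2$.

Parametrizing a neighbourhood of $\xi_*$ in $\mathcal L$ by a ball in $T_{\xi_*}\mathcal L$ completes the proof. ∎

**Remark.** The points $\xi_*$ of maximal rank in Step 3 form a nonempty open subset of $\mathcal M$. For simply connected domains, $\mathcal M$ is open in $X_{\mathbb R}$. In that case, isospectral deformations exist at every point of a nonempty open set of a Banach space of analytic perturbations. We make no claim about genericity in the $C^\infty$ topology.

## References

[BN] D. Bucur, M. Nahon, *Stability and instability issues of the Weinstock inequality*, Trans. Amer. Math. Soc. 374 (2021).

[DGMRV] E. Dryden, C. Gordon, J. Moreno, J. Rowlett, C. Villegas-Blas, *The Steklov spectrum of convex polygonal domains I: spectral finiteness*, J. Geom. Anal. 35 (2025), 91.

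[E] J. Edward, *An inverse spectral result for the Neumann operator on planar domains*, J. Funct. Anal. 111 (1993).

[GP] A. Girouard, I. Polterovich, *Spectral geometry of the Steklov problem*, J. Spectr. Theory 7 (2017), 321–359.

[GPPS] A. Girouard, L. Parnovski, I. Polterovich, D. Sher, *The Steklov spectrum of surfaces: asymptotics and invariants*, Math. Proc. Cambridge Philos. Soc. 157 (2014).

[HST] T. Hu, J. Shi, Q. Tang, *Strictly convex Steklov-isospectral plane domains*, arXiv:2608.10557.

[JS] A. Jollivet, V. Sharafutdinov, *Steklov zeta-invariants and a compactness theorem for isospectral families of planar domains*, J. Funct. Anal. 275 (2018), 1712–1755.

[JW1] Y. Jin, Z. Wang, *Steklov spectral geometry for annular surfaces: inverse spectral results and isospectral compactness*, arXiv:2607.10108.

[JW2] Y. Jin, Z. Wang, *The Steklov determinant and compactness of isospectral planar domains*, arXiv:2608.22330.

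[KM] T. Kappeler, B. Mityagin, *Estimates for periodic and Dirichlet eigenvalues of the Schrödinger operator*, SIAM J. Math. Anal. 33 (2001).

[MS] E. Malkovich, V. Sharafutdinov, *Zeta-invariants of the Steklov spectrum of a planar domain*, Siberian Math. J. 56 (2015); arXiv:1404.2117.

[P] M. C. Pereira, *Parabolic problems in highly oscillating thin domains*, arXiv:1312.1131.

[PST] I. Polterovich, D. Sher, J. Toth, *Nodal length of Steklov eigenfunctions on real-analytic Riemannian surfaces*, arXiv:1506.07600.

[Z] S. Zelditch, *Survey of the inverse spectral problem*, arXiv:math/0402356.
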